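\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SSupp}{SS}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Bun}{\mathrm{Bun}}
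\newcommand{\IC}{\mathrm{IC}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Htop}{H_c^{\mathrm{top}}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}

\title[Hecke eigenforms and cycles]{Hecke eigenforms with arbitrary ramification and cycles on varieties of Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hecke eigenspaces, Hecke graphs, ramification, Eisenstein series, Langlands parameters, zeros of $L$-functions, Chow groups}

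\begin{abstract}
We determine the Hecke eigenspaces of automorphic forms on $\GL_n$ over a global field, at every eigenvalue and with arbitrary ramification at the finite places. To a cuspidal support $\sigma$ we attach an explicit affine variety $Z_\sigma$, built from zeros of Rankin--Selberg $L$-functions and from local Langlands parameters. We prove that the space of all automorphic forms with support $\sigma$, including residues and derivatives of Eisenstein series, is dual as a representation to the equivariant homology of $Z_\sigma$. The eigenforms are the top-weight part of the compactly supported cohomology of $Z_\sigma$. Without ramification, they are the linear forms on its Chow group. Over a function field we deduce formulas for the joint eigenspaces of the Hecke graphs at one point, which may be ramified. Over a number field the forms are taken to be spherical at infinity.
\end{abstract}
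\maketitle
\tableofcontents

\section{Introduction}

A cuspidal Hecke eigenform on $\GL_n$ is determined by its eigenvalues, up to the choice of local vectors at the ramified places. For the remaining automorphic forms the situation is less clear. They are spanned by Taylor coefficients of Eisenstein series, but these series have poles and zeros, and the Hecke operators act on the coefficients with Jordan blocks. The number of eigenforms with a given eigenvalue depends on how the blocks fit together. Franke's filtration \cite{Fra98} describes certain subquotients of the space of automorphic forms (see \cite{GG24} for $\GL_n$), but it does not give the extensions between them.

Over the function field of a curve, this is a question about the adjacency operators of the graphs of Hecke operators on $\Bun_{G,D}$, introduced by Lorscheid \cite{Lor13}. In rank two it was studied by Li \cite{Li79}, by Alvarenga and Bonnel \cite{AB24}, and by Kashyap and Zveryk \cite{KZ1,KZ2}. The latter allow any level $D$, including ramification at the Hecke point. For $\PGL_2$ they bound the dimension of each eigenspace from both sides, show that the lower bound is attained at all but finitely many eigenvalues, and raise the possibility that it is always attained.

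We compute the eigenspaces in every rank and at every level, including at the exceptional eigenvalues. The answer is given on the spectral side of the Langlands correspondence, and it has the same form for function fields and number fields.

\subsection{Main results}

Let $F$ be a global field, $G=\GL_n$, and $\nu=|\det|$. Fix a finite set $S$ of finite places. We consider automorphic forms that are spherical at all other places, including the archimedean ones. The systems of Hecke eigenvalues that occur are indexed by the unordered tuples $\sigma=(\tau_1,\dots,\tau_k)$ of cuspidal representations, not necessarily unitary, of total degree $n$.

For cuspidal $\tau,\tau'$, let $m(\tau,\tau')\ge0$ be the order of the zero at $s=1$ of the complete $L$-function $L(s,\tau\times\tau'^\vee)$. The functional equation gives $m(\tau,\tau')=m(\tau',\tau\nu)$. Let $U_\tau$ be a vector space whose dimension is the multiplicity of $\tau$ in $\sigma$, and put $L=\prod_\tau\GL(U_\tau)$. When $S=\varnothing$, the variety $Z_\sigma$ consists of the collections of linear maps $\xi^a_{\tau,\tau'}:U_\tau\to U_{\tau'}$, for $1\le a\le m(\tau,\tau')$, such that
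\begin{equation}\label{eq:mesh}
\sum_{\tau'}\sum_a\xi^a_{\tau',\tau\nu}\,\xi^a_{\tau,\tau'}=0\qquad\text{for every }\tau .
\end{equation}

\begin{theorem}\label{t:intro_chow}
For every $\sigma$, the space of everywhere unramified Hecke eigenforms with eigenvalue $\sigma$ is dual to the Chow group $\CH_*(Z_\sigma)\otimes\CC$.
\end{theorem}

This is Theorem \ref{t:chow}. For example, the Hecke eigenspaces on $\GL_3(\ZZ)\backslash\GL_3(\RR)/\mathrm O(3)$ are lines, except at the parameters $(s,s+\varrho,s+1)$ with $\varrho$ a nontrivial zero of the Riemann zeta function, where they are planes. For $\GL_n(\ZZ)$ the dimension can be exponentially large in $n$ (Example \ref{ex:Z}).

For general $S$, each $v\in S$ adds to the definition of $Z_\sigma$ a deformation of the monodromy operator at $v$, which contributes a linear term to \eqref{eq:mesh}. A compact open subgroup $K=\prod_{v\in S}K_v$ determines a sum $\cP_K$ of intersection complexes. They come from the varieties of local Langlands parameters, and the complex attached to a local representation $\pi$ is taken $\dim\pi^{K_v}$ times. See Definition \ref{d:Z}. We write $\Htop$ for the sum over $j$ of the quotients of weight $j$ of $H^j_c$.

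\begin{theorem}\label{t:intro_main}
Let $S$ and $\sigma$ be arbitrary.
\begin{enumerate}[label=(\roman*)]
\item The generalized eigenspace with eigenvalue $\sigma$ is dual to the completed $L$-equivariant cohomology with supports in $Z_\sigma$, with coefficients in these intersection complexes. The duality respects the Hecke operators outside $S$ and the action of $\prod_{v\in S}G(F_v)$.
\item For every $K$, the space of eigenforms of level $K$ and eigenvalue $\sigma$ is isomorphic to $\Htop(Z_\sigma,\cP_K)$.
\end{enumerate}
\end{theorem}

These are Theorems \ref{t:main} and \ref{t:eigenforms}. Part (i) determines the space of automorphic forms as a representation, with all its extensions. In particular, we can impose the eigenvalue condition at a single place.

\begin{theorem}\label{t:intro_graphs}
Let $X$ be a smooth projective geometrically connected curve over $\FF_q$, $D$ an effective divisor, and $x$ a closed point. Write $D=D'+d_x[x]$ with $x\notin\supp D'$. Consider the joint eigenspace, with eigenvalues $\lambda_1,\dots,\lambda_n$, of the $n$ fundamental Hecke operators at $x$ on the space of all functions on $\Bun_{G,D}(\FF_q)$.
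\begin{enumerate}[label=(\roman*)]
\item If $d_x=0$, it is isomorphic to
\[
\bigoplus_\sigma\Htop\bigl(L_x\times^LZ_\sigma,\cP_{K(D)}\bigr).
\]
The sum is over the $\sigma$ with the prescribed Satake parameter at $x$, and $L_x\subset\GL_n(\CC)$ is the centralizer of this parameter.
\item If $d_x\ge1$ and all $\lambda_j\ne0$, it is a finite sum of the spaces $\Htop(Z_{\sigma,\chi},\cP_{K(D')})$. Here $Z_{\sigma,\chi}\subset L_x\times^LZ_\sigma$ is the locus where the monodromy operator at $x$ is upper triangular.
\end{enumerate}
For $\PGL_n$ one keeps the terms with trivial central character.
\end{theorem}

These are Theorems \ref{t:unramified_x} and \ref{t:ramified_x}. At a point outside the level, the Eisenstein part of the eigenspace for $\PGL_2$ always has the dimension given by the lower bound of \cite{KZ1}, in agreement with \cite{Li79}. The analogous statement for $\PGL_n$ fails for every $n\ge3$ and every curve of positive genus (Corollary \ref{c:borel}).

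Several earlier works are close to ours. Schiffmann and Vasserot \cite{SV12} related unramified Eisenstein series on a curve to the $K$-theory of commuting varieties. Kapranov, Schiffmann and Vasserot \cite{KSV1,KSV2} described unramified Hall algebras as shuffle algebras and found the cubic relations caused by zeros of the zeta function. Negu\c{t}, Sala and Schiffmann \cite{NSS} obtained presentations of such algebras. Proposition \ref{p:lattices} is a ramified form of the shuffle description. The interpretation of $L$-functions in Eisenstein series as characteristic classes, combined with a decomposition by nilpotent orbits, is due to Kazhdan and Okounkov \cite{KO}.

For everywhere unramified functions over a function field and general $G$, a spectral description comes from the geometric Langlands correspondence \cite{GR}. Gaitsgory, V.~Lafforgue and Raskin \cite{GLR} compute the subquotients of its filtration by nilpotent orbits. With ramification, a description by coherent sheaves was conjectured by Zhu \cite{Zhu}. Theorem \ref{t:intro_main} is a counterpart of these statements in terms of constructible sheaves. We neither use nor prove the coherent statements. We also need no global Galois representations, Riemann hypothesis or Ramanujan conjecture, which is why the proof applies to number fields.

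\subsection{Overview}
In Section \ref{s:notation} we fix notation and write the dual of a generalized eigenspace in terms of lattices in one generic induced representation. In Section \ref{s:spectral} we define $Z_\sigma$ and realize each of these lattices geometrically. Section \ref{s:geometry} contains the main work. We prove that the equivariant homology of $Z_\sigma$ is generated by the geometric lattices and has no torsion, and then match the two families of lattices using Whittaker coefficients. Section \ref{s:eigenforms} treats eigenspaces and examples.

\section{Automorphic forms and notation}\label{s:notation}

All representations and cohomology groups have complex coefficients. The following notation is used throughout.
\begin{itemize}
\item $\AA$ is the adele ring of $F$, and $G_S=\prod_{v\in S}G(F_v)$. The group $K^S$ is the product of the standard maximal compact subgroups at all places outside $S$.
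\item $\cA$ is the space of $K^S$-invariant automorphic forms on $G(F)\backslash G(\AA)$. No central character is fixed.
\item $\TT$ is the spherical Hecke algebra of the finite places outside $S$.
\item A \textbf{cuspidal representation} $\tau$ is a cuspidal automorphic representation of some $\GL_d(\AA)$ that is spherical outside $S$. The real number $r(\tau)$ is the one for which $\tau\nu^{-r(\tau)}$ is unitary.
\item $\sigma=(\tau_1,\dots,\tau_k)$ is a tuple of cuspidal representations of total degree $n$, and $r_i=r(\tau_i)$. Its stabilizer in the symmetric group is $W$.
\item $R=\CC[[z_1,\dots,z_k]]$, with fraction field $\KK$. On any space with an action of $W$ we put $\Tr=\sum_{u\in W}u$.
\item $\cA_\sigma\subset\cA$ is the generalized eigenspace of $\TT$ for the Satake parameters of $\tau_1\times\dots\times\tau_k$. The sign $\times$ denotes normalized induction from an upper triangular parabolic subgroup.
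\item $M_\sigma$ is the smooth dual of the $G_S$-representation $\cA_{\sigma^\vee}$. Thus $M_\sigma^K$ is the full linear dual of $\cA^K_{\sigma^\vee}$ for compact open $K\subset G_S$.
\end{itemize}
The involution $g\mapsto{}^tg^{-1}$ identifies $\cA_{\sigma^\vee}$ with $\cA_\sigma$. So $M_\sigma$ is also the dual of $\cA_\sigma$, with the action twisted by this involution.

\subsection{Rankin--Selberg $L$-functions}
We need the following facts \cite{JS81,Sha81,MW89}, \cite[Appendice B]{Laf02}. Let $\tau,\tau'$ be unitary. The complete function $L(s,\tau\times\tau'^\vee)$ is meromorphic and satisfies a functional equation. Its zeros lie in $0<\operatorname{Re}s<1$. Its poles are simple, and they are the points $s$ where $\tau'\simeq\tau\nu^s$ or $\tau'\simeq\tau\nu^{s-1}$. Its local factors have no poles in $\operatorname{Re}s\ge1$. For arbitrary $\tau,\tau'$ it follows that
\begin{equation}\label{eq:m}
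m(\tau,\tau')=m(\tau',\tau\nu),\qquad m(\tau,\tau')\ne0\ \Longrightarrow\ 0<r(\tau')-r(\tau)<1 .
\end{equation}
We write $L^S$ for the complete $L$-function with the factors at $S$ removed.

The Satake parameters of $\tau_1\nu^{z_1}\times\dots\times\tau_k\nu^{z_k}$ define a homomorphism $\TT\to R^W$.

\begin{lemma}\label{l:dense}
The maximal ideal of $\TT$ attached to $\sigma$ generates the maximal ideal of $R^W$.
\end{lemma}
\begin{proof}
The cotangent space of $R^W$ has as a basis the power sums $p_{\tau,j}=\sum_{\tau_i=\tau}z_i^j/j!$, where $j\ge1$ is at most the multiplicity of $\tau$. The higher power sums vanish in it. Let $a_\tau(v,l)$ be the $l$-th power sum of the Satake parameters of $\tau_v$. The $l$-th power sum at $v$ is an element of $\TT$ with differential
\[
\sum_{\tau,j}a_\tau(v,l)(-l\log q_v)^j\,p_{\tau,j}.
\]
Suppose that a nonzero linear form $p_{\tau,j}\mapsto c_{\tau,j}$ kills all these differentials. Among the $\tau$ with some $c_{\tau,j}\ne0$, choose $\tau_0$ with $r(\tau_0)$ minimal. Multiply by $a_{\tau_0^\vee}(v,l)q_v^{-ls}/l$ and sum over $v$ and $l$. We get
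\[
\sum_{\tau,j}c_{\tau,j}\frac{d^j}{ds^j}\log L^{S\cup\infty}(s,\tau\times\tau_0^\vee)=0 .
\]
At $s=1$ the terms with $\tau\ne\tau_0$ are regular. The terms with $\tau=\tau_0$ have poles of distinct orders, a contradiction.
\end{proof}

\subsection{Eisenstein lattices}
Let $w$ be a total order on $\{1,\dots,k\}$, written $<_w$. Take the product of the representations $\tau_i\nu^{z_i}$ in this order, regard $z$ as a formal variable, and pass to $K^S$-invariants. The result is a representation $I_w$ of $G_S$ over $R$, and each $I_w^K$ is free of finite rank. The family $\tau_i^\vee\nu^{-z_i}$ gives the dual representation $I_w^\vee$.

We use the following results on the Eisenstein series $\mathrm{Eis}(\varphi,z)$ attached to sections $\varphi$ of these families.
\begin{enumerate}[label=(E\arabic*)]
\item The series and the global intertwining operators between different orders are meromorphic. The operators are transitive, preserve the series, and preserve the pairings between $I_w$ and $I_w^\vee$. The cuspidal components of the constant terms of $\mathrm{Eis}(\varphi,z)$ are the sums of the images of $\varphi$ under these operators \cite[II.1, IV.1]{MW95}.
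\item An automorphic form is zero if all its constant terms, including the form itself, have zero cuspidal component \cite[I.3.7]{MW95}.
\item We have $\cA=\bigoplus_\sigma\cA_\sigma$, with $\sigma$ taken up to order. The space $\cA_\sigma$ is spanned by the Taylor coefficients at $z=0$ of the series $d(z)\mathrm{Eis}(\varphi,z)$, where $d\ne0$ clears the poles. This is \cite{Fra98} for number fields and \cite[Appendix II]{MW95} for function fields, together with strong multiplicity one \cite{JS81}.
\end{enumerate}
The span in (E3) does not depend on $d$. By (E1) it does not depend on the order either.

We use the intertwining operators to identify all the spaces $I_w\otimes_R\KK$ with one representation $\II$, in which the $I_w$ are lattices. It is absolutely irreducible, because the induced representation is irreducible for $z$ in general position. Permuting the variables gives a semilinear action of $W$ on $\II$, which commutes with $G_S$ and satisfies $uI_w=I_{uw}$.

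\begin{proposition}\label{p:lattices}
There is an isomorphism $M_\sigma\simeq\sum_w\Tr(I_w)\subset\II$ compatible with $G_S$ and $\TT$. In particular, the action of $\TT$ on $M_\sigma$ extends to $R^W$.
\end{proposition}
\begin{proof}
Let $\ell\in M_\sigma$, and let $\psi$ be a holomorphic section of the dual family. Apply $\ell$ to each Taylor coefficient of $d(z)\mathrm{Eis}(\psi,z)$ and divide by $d$. This gives an element $\langle j(\ell),\psi\rangle\in\KK$, and so defines an equivariant map $j:M_\sigma\to\II$. It is injective by (E3).

Let $\mathrm{Pol}$ be the space of polynomials in the functions $\log|\det g_i|$ on the Levi subgroup. We identify its linear dual with $R$ so that $a\in R$, applied termwise to $\prod|\det g_i|^{-z_i}$, gives $a(z)$. For a form in $\cA_{\sigma^\vee}$, the cuspidal components of the constant terms lie in the sum of the spaces $(I_w^\vee|_{z=0})\otimes\mathrm{Pol}$, with one term for each $W$-orbit of orders. Hence every $\varphi\in I_w$ defines a functional $\varepsilon_w(\varphi)\in M_\sigma$.

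By (E2), $\cA^K_{\sigma^\vee}$ embeds in the $K$-invariants of this sum. Every linear form on a subspace extends to the whole space, so the $\varepsilon_w(\varphi)$ span $M_\sigma$. The terms of the constant term formula that contribute to $\varepsilon_w$ are those of the orders $uw$, $u\in W$. Thus (E1) gives $j(\varepsilon_w(\varphi))=\Tr(\varphi)$.
\end{proof}

The relative position of the lattices is recorded by a Whittaker functional.

\begin{proposition}\label{p:whittaker}
There is a $\KK$-linear, $W$-equivariant Whittaker functional $\omega:\II\to\KK$ for $G_S$ such that, for every $w$,
\[
\omega(I_w)=R\cdot\prod_{i<_wj}L^S(1+z_i-z_j,\tau_i\times\tau_j^\vee)^{-1}.
\]
\end{proposition}
\begin{proof}
Let $\omega(\varphi)$ be the value of the Whittaker coefficient of $\mathrm{Eis}(\varphi,z)$ at a fixed $g\in G(\AA)$ with trivial components at $S$. By (E1), this is well defined on $\II$ and $W$-equivariant. It unfolds to a product of local Jacquet integrals \cite[Chapter 7]{Sha10}.

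At $v\in S$, the Jacquet integral is entire in $z$ and is a nonzero functional at $z=0$. At $v\notin S$, its value on the spherical vector is $\prod_{i<_wj}L_v(1+z_i-z_j,\tau_i\times\tau_j^\vee)^{-1}$ times the normalized spherical Whittaker function, up to a unit of $R$ \cite{CS80,Jac67}. That function is entire in $z$, is independent of $w$, and is not identically zero on $G(F_v)$ at $z=0$. Choose $g_v$ where it is nonzero, with $g_v=1$ for almost all $v$.
\end{proof}

\section{Transition to the spectral side}\label{s:spectral}

\subsection{The local dictionary}
Let $\rho$ be a semisimple $n$-dimensional representation of the Weil group of a non-archimedean completion $F_v$. Put
\[
L_\rho=\Aut(\rho),\qquad V_\rho=\{N\in\End_\CC(\rho):\rho(g)N\rho(g)^{-1}=|g|N\text{ for all }g\}.
\]
Here $|g|=q_v^{-1}$ for a geometric Frobenius element. The trace identifies $V_\rho^*$ with the space defined in the same way by $|g|^{-1}$.

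The Vogan variety $V_\rho$ is a space of representations of a union of equioriented quivers of type $A$. It has finitely many $L_\rho$-orbits, with connected stabilizers. The local Langlands correspondence labels the orbits by the irreducible representations $\pi$ of $G(F_v)$ with supercuspidal support $\rho$. The only generic one corresponds to the open orbit. Let $\IC_\pi$ be the intersection complex that extends the constant sheaf in degree $0$ on the orbit of $\pi$. A \textbf{semisimple complex} is a finite sum of shifts of the $\IC_\pi$.

Let $\mathsf E_\rho$ be the completion by degree of $\Ext^*_{L_\rho}(\bigoplus\IC_\pi,\bigoplus\IC_\pi)$. We view an $\mathsf E_\rho$-module $\Lambda$ as a linear functor $P\mapsto\Lambda(P)$ on semisimple complexes and their equivariant morphisms of all degrees.

Given an ordered decomposition $\rho=\rho_1\oplus\dots\oplus\rho_t$, put $V^0=\bigoplus V_{\rho_a}$. Let $V^+\subset V_\rho$ consist of the maps from earlier summands to later ones. The diagram
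\[
V^0\xleftarrow{\ p\ }V^0\oplus V^+\xrightarrow{\ i\ }V_\rho
\]
defines the functor $\Res=p_*i^!$, which preserves semisimple complexes \cite{Lus91,Bra03}. The next theorem collects known results in the form we need.

\begin{theorem}\label{t:local}
The category of finite length smooth representations of $G(F_v)$ with supercuspidal support $\rho$ is equivalent to the category of finite-dimensional $\mathsf E_\rho$-modules. The equivalences can be chosen with the following properties.
\begin{enumerate}[label=(\roman*)]
\item An irreducible $\pi$ corresponds to the functor with value $\CC$ on $\IC_\pi$ and $0$ on the other intersection complexes.
\item If $\pi_a$ corresponds to $\Lambda_a$, then $\pi_1\times\dots\times\pi_t$ corresponds to $(\Lambda_1\boxtimes\dots\boxtimes\Lambda_t)\circ\Res$.
\item The Bernstein centre acts through its completion at $\rho$. This is identified with the completion of $H^*_{L_\rho}=\CC[\operatorname{Lie}L_\rho]^{L_\rho}$ by the map $y\mapsto\rho\otimes|\cdot|^y$.
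\end{enumerate}
\end{theorem}
\begin{proof}
In any characteristic, the Bernstein blocks of $G(F_v)$ are module categories of tensor products of affine Hecke algebras of type $A$, compatibly with induction \cite{BK99,Hei11,Roc02}. The completions of these algebras at central characters are completed quiver Hecke algebras, again compatibly with induction \cite{BrK09,Rou12}. These two steps are assembled in \cite[Section 3]{Gur}. We take the polynomial generators of the quiver Hecke algebra to be suitably scaled logarithms of the Bernstein generators, as allowed by \cite{Web20}. This gives (iii).

By \cite{VV11,Rou12}, the quiver Hecke algebra is the $\Ext$-algebra of the direct images of the constant sheaves on the varieties of stable complete flags. Every $\IC_\pi$ occurs in these direct images up to shift. The embeddings of quiver Hecke algebras come from Lusztig's induction functor, whose right adjoint is $\Res$ up to shift. This gives (ii).

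The labelling in (i) is forced by (ii). For supercuspidal $\pi_0$, the product $\pi_0\times\pi_0\nu\times\dots\times\pi_0\nu^{l-1}$ corresponds to a quotient of the functor $\Ext^*(\CC,-)$. So its irreducible quotient, the generalized Steinberg representation, is attached to the constant sheaf. A product of such representations in Langlands order then corresponds to the costalk at the associated operator $N$, because $N+V^+$ is one orbit of the unipotent radical. With the perverse grading, the lowest degree part of this costalk functor is the simple module attached to the orbit of $N$. Hence that module is the Langlands quotient.
\end{proof}

\begin{remark}\label{r:functors}
We apply the theorem to $G_S$ by taking tensor products. By inverse limits it extends to the representations $I_w$ and $M_\sigma$, and then to $\II$.

An exact linear functor from finite-dimensional $\mathsf E_\rho$-modules to finite-dimensional vector spaces is represented by a projective $\mathsf E_\rho$-module. It is therefore determined up to isomorphism by its dimensions on simple objects. In particular, the functor of $K_v$-invariants is evaluation at
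\[
P_{K_v}=\bigoplus_\pi\IC_\pi^{\oplus\dim\pi^{K_v}},
\]
and the functor of Whittaker coinvariants is evaluation at the constant sheaf $\CC$.
\end{remark}

\subsection{The variety of parameters}
Put $U=\CC^k=\bigoplus_\tau U_\tau$, where $U_\tau$ is spanned by the coordinate lines $i$ with $\tau_i=\tau$. Let $T$ be the diagonal torus of $L=\prod\GL(U_\tau)$, and let $\fl=\operatorname{Lie}L$. The completions of $H_T^*$ and $H^*_L$ are $R$ and $R^W$. Put
\[
Y=\bigoplus_{\tau,\tau'}\Hom(U_\tau,U_{\tau'})^{\oplus m(\tau,\tau')},\qquad E=\bigoplus_\tau\Hom(U_\tau,U_{\tau\nu}).
\]
We write a point of $Y$ as a sequence of operators $\xi^a\in\End(U)$, where the block $\xi^a_{\tau,\tau'}$ is zero for $a>m(\tau,\tau')$. A point $e\in E^*$ is an operator on $U$ that maps each $U_{\tau\nu}$ to $U_\tau$.

For a finite place $v$, let $(\rho_{\tau,v},N_{\tau,v})$ be the Weil--Deligne parameter of $\tau_v$. Complete $N_{\tau,v}$ to an $\mathfrak{sl}_2$-triple whose neutral element commutes with $\rho_{\tau,v}$ and whose third element lies in $V^*_{\rho_{\tau,v}}$. We use the same vector space and the same triple for $\tau$ and $\tau\nu$. Taking direct sums gives
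\[
\rho_v=\bigoplus_\tau\rho_{\tau,v}\otimes U_\tau
\]
with a triple $(N_v,H_v,N_v^-)$. Write $L_v=L_{\rho_v}$ and $V_v=V_{\rho_v}$. The subgroup $L\subset L_v$ and the operators $1\otimes e\in V_v^*$ commute with the triple. Put
\[
\Sigma_v=\{n\in V_v:[N_v^-,n]=0\},\qquad\text{so that}\qquad V_v=[\operatorname{Lie}L_v,N_v]\oplus\Sigma_v .
\]

\begin{definition}\label{d:Z}
Let $\Omega=Y\oplus\bigoplus_{v\in S}\Sigma_v$. For $y=(\xi,(n_v))\in\Omega$ and $e\in E^*$, put
\[
f(y,e)=\sum_a\tr\bigl(e\,(\xi^a)^2\bigr)+\sum_{v\in S}\tr\bigl((1\otimes e)\,n_v\bigr).
\]
The \textbf{variety of parameters} is
\[
Z_\sigma=\{y\in\Omega:f(y,e)=0\text{ for all }e\in E^*\}.
\]
Given semisimple complexes $P_v$ on $V_v$ for $v\in S$, let $\cP$ be the pullback of $\boxtimes_vP_v$ to $\Omega$ under $y\mapsto(N_v+n_v)_v$. For $P_v=P_{K_v}$ we denote it by $\cP_K$.
\end{definition}

\begin{remark}
Let $F=\FF_q(X)$ and $S=\varnothing$, and let $\rho_\sigma$ be the local system attached to $\sigma$ in \cite{Laf02}. Then $Y$ and $E$ are the generalized $1$-eigenspaces of Frobenius on $H^1$ and $H^2$ of $\End\rho_\sigma$ over $\overline{\FF}_q$. By Poincar\'e duality, in suitable bases \eqref{eq:mesh} is the equation $\xi\cup\xi=0$. This is the obstruction to building a local system with semisimplification $\rho_\sigma$ from the extension classes $\xi$. The remark explains the name of $Z_\sigma$ and is not used below.
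\end{remark}

For each of our spaces of operators, the subscript $ij$ denotes the $T$-weight space of maps from the $i$-th summand to the $j$-th. We put $\Omega_w=\bigoplus_{i<_wj}\Omega_{ij}$, and define $E^*_w$ in the same way. Both are stable under the Borel subgroup $B_w\subset L$ whose root spaces are the $\fl_{ij}$ with $i<_wj$. Let $r(t)=\operatorname{diag}(t^{r_i})\in T$ for $t>0$.

\begin{lemma}\label{l:orders}
If $\Omega_{ij}\ne0$, then $r_j>r_i$. Thus $r(t)$ contracts $\Omega$ to the origin as $t\to0$. For $i\ne j$,
\[
\operatorname{ord}_{s=1}L^S(s,\tau_i\times\tau_j^\vee)=\dim\Omega_{ij}-\dim\fl_{ij}-\dim E_{ij}.
\]
\end{lemma}
\begin{proof}
The dual of $(\Sigma_v)_{ij}$ is the $|\cdot|^{-1}$-eigenspace in the kernel of the monodromy operator on $\Hom(\rho_{\tau_j,v},\rho_{\tau_i,v})$. Its dimension is the order of the pole of $L_v(s,\tau_i\times\tau_j^\vee)$ at $s=1$. Such a pole requires $r_j>r_i$. Together with \eqref{eq:m}, this proves the first claim. The second follows because the complete $L$-function has order $\dim Y_{ij}-\dim\fl_{ij}-\dim E_{ij}$ at $s=1$.
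\end{proof}

The slice $N_v+\Sigma_v$ is transverse to the orbits near $N_v$, and hence everywhere by the contraction. It meets the orbit of $N_v$ only in $N_v$.

An ordered partition of $\{1,\dots,k\}$ defines a cocharacter $c$ of $T$, with weight $a$ on the $a$-th part. The superscripts $+$, $0$, $-$, $\ge0$ will refer to the weights of $c$. Thus $+$ denotes maps from earlier parts to later parts. Let $\cP^0=p_*i^!\cP$ for the diagram $\Omega^0\leftarrow\Omega^{\ge0}\to\Omega$.

\begin{lemma}\label{l:restriction}
Up to a shift, $\cP^0$ is the pullback of $\boxtimes_v\Res P_v$ to $\Omega^0$. The isomorphism is $T$-equivariant and natural in the $P_v$.
\end{lemma}
\begin{proof}
The factor $Y$ only contributes a shift, so we treat one place and drop $v$. By transversality, $*$-restriction and $!$-restriction to the slices agree up to shift. Let $\mathfrak n$ be a $T$-stable complement to the centralizer of $N$ in $(\operatorname{Lie}L_v)^+$. Consider the map
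\[
\mathfrak n\times(N+\Sigma^{\ge0})\longrightarrow N+\Sigma^0+V^+,\qquad(g,y)\mapsto(1+g)\,y\,(1+g)^{-1}.
\]
It is $T$-equivariant, commutes with the projections to $\Sigma^0$, and has bijective differential at $(0,N)$. A large multiple of $c$, plus a rational approximation to $r$, has positive weights on both sides. Hence the map is an isomorphism. By equivariance, the $!$-pullback of $P$ is constant along $\mathfrak n$. Pushing forward to $\Sigma^0$ proves the lemma.
\end{proof}

\begin{corollary}\label{c:induced}
The cohomology with supports $H^*_{T,\Omega_w}(\Omega,\cP)$ is free over $H_T^*$ and surjects onto $H^*_{\Omega_w}(\Omega,\cP)$. As a functor of $(P_v)$, its completion corresponds to $I_w$.
\end{corollary}
\begin{proof}
Take the partition into singletons, ordered by $w$. Then $\Omega^0=0$. Each $\tau_{i,v}$ is generic, so $N_{\tau_i,v}$ lies in the open orbit. By Lemma \ref{l:restriction}, $\cP^0$ is a sum of shifts of the constant equivariant sheaf on a point. This gives the first claim.

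For one factor, consider the completed $\GG_m$-equivariant stalk at $N_{\tau_i,v}$. This functor vanishes on all nonconstant intersection complexes. On the constant sheaf it has the value $\CC[[z_i]]$, and the endomorphism ring $H^*_{L_\rho}$ of that sheaf acts by restriction to scalar matrices. By Theorem \ref{t:local}(i) and (iii), the functor attached to $\tau_{i,v}\nu^{z_i}$ has the same description. So the two are isomorphic. Now apply Theorem \ref{t:local}(ii) and Lemma \ref{l:restriction}.
\end{proof}

\section{Geometry of the variety of parameters}\label{s:geometry}

Fix $\cP$, and use the same letter for its pullback to $\Omega\times E^*$. Let $A$ be a locally closed semialgebraic subset of $\Omega$ or of $\Omega\times E^*$, stable under a subgroup $L'\subset L$. We write
\[
H_{L'}(A)=H^*_{L'}(A,i_A^!\cP),
\]
and omit $L'$ when it is trivial. Shifts of degree are suppressed in this section. For closed $A$ this is cohomology with supports in $A$, and for constant $\cP$ it is Borel--Moore homology. It is covariant for closed inclusions and has the usual long exact sequences. We use two standard facts.
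\begin{enumerate}[label=(H\arabic*)]
\item Let $L'$ be connected, with Borel subgroup $B'$ and maximal torus $T'\subset B'$. Then $H_{B'}(A)=H_{T'}(A)=H^*_{T'}\otimes_{H^*_{L'}}H_{L'}(A)$, and integration over $L'/B'$ maps this onto $H_{L'}(A)$. For $L'=L$, the integration is $\pm\Tr(\delta^{-1}\,\cdot\,)$ after inverting
\[
\delta=\prod_{i<j,\ \tau_i=\tau_j}(z_i-z_j).
\]
\item If a subtorus $T'\subset T$ has no fixed point in $A$, then $H_T(A)$ vanishes after localization at the prime ideal of $\operatorname{Lie}T'$.
\end{enumerate}

Put
\[
C=\{(y,e)\in\Omega\times E^*:\operatorname{Re}f(y,e)\ge0\}.
\]
The complement of $C$ is a bundle of open half-spaces over $\Omega\setminus Z_\sigma$. Therefore
\begin{equation}\label{eq:reduction}
H_L(Z_\sigma)\simeq H_L(C).
\end{equation}
This is the dimensional reduction used for cohomological Hall algebras \cite{Dav17}. It lets us filter by the finitely many $L$-orbits in $E^*$. For $O\subset E^*$, put $C_O=C\cap(\Omega\times O)$. For a point $e$, put $f_e=f(\cdot,e)$ and regard $C_e$ as a subset of $\Omega$.

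\subsection{The fibre over one orbit}
Every orbit in $E^*$ contains an operator $e$ in Jordan form. It partitions $\{1,\dots,k\}$ into \textbf{strings} $(i_1,\dots,i_l)$ with $\tau_{i_{a+1}}=\tau_{i_a}\nu^{-1}$. The operator $e$ maps each basis vector of a string to the next one and kills the last. The \textbf{centre} of a string is the mean of its numbers $r_i$.

Order the strings so that their centres weakly increase. From now on, $c$ and the superscripts refer to this ordered partition. Let $w$ be the order obtained by listing the strings one after another, each from $i_1$ to $i_l$. By Lemma \ref{l:orders} and \eqref{eq:m},
\[
\Omega_w=\Omega^+,\qquad E_w^*=(E^*)^{\ge0},\qquad Y^0=0 .
\]
The stabilizer $L_e$ is connected. The elements of $T$ that are scalar on each string form a maximal torus $T_e$ of $L_e$.

\begin{lemma}\label{l:strings}
Let $\alpha$ be a nonzero linear map from the span of a string $\Delta$ to the span of a string $\Delta'$. Suppose that $\alpha e=\pm e\alpha$ and that $\alpha$ raises the numbers $r_i$ by $\theta$. Then the centre of $\Delta'$ is at least the centre of $\Delta$ plus $\theta$. In case of equality, $\alpha$ is bijective.
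\end{lemma}
\begin{proof}
The first vector of $\Delta$ generates it under $e$, so it is not killed by $\alpha$. The image of $\alpha$ is $e$-stable, so it contains the last vector of $\Delta'$. Hence both the largest and the smallest value of $r_i$ increase by at least $\theta$ from $\Delta$ to $\Delta'$. If both increase by exactly $\theta$, the strings have the same length and $\alpha$ maps a generator to a generator.
\end{proof}

We write $\SSupp$ for singular support. By its definition \cite[Section 5.1]{KS90}, the stalk of $R\Gamma_{C_e}\cP$ vanishes at every point $y$ with $f_e(y)=0$ and $df_e(y)\notin\SSupp\cP$.

\begin{lemma}\label{l:critical}
Let $y=(\xi,(n_v))$ satisfy $df_e(y)\in\SSupp\cP$. Then $(N_v+n_v,1\otimes e)\in\SSupp P_v$ for all $v\in S$, and $y\in\Omega^+$.
\end{lemma}
\begin{proof}
Fix $v$, drop it from the notation, and write $e$ for $1\otimes e$. The annihilator of $\Sigma$ in $V^*$ lies in the image of $\ad N^-$. The slice is non-characteristic, so there is $\eta$ in this image with $(N+n,e+\eta)\in\SSupp P$. Singular supports of equivariant complexes consist of commuting pairs. Therefore
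\[
[n,e]+[N,\eta]+[n,\eta]=0 .
\]
Suppose that $\eta\ne0$, and let $\eta_l$ be its component of highest $\ad H$-weight $l$. The weights of $n$ are $\le0$, so $[n,\eta]$ has no component of weight $l+2$. Since $[n,e]\in\ker\ad N^-$, we get
\[
[N,\eta_l]\in\ker\ad N^-\cap\operatorname{im}\ad N=0 .
\]
Then $\eta_l\in\ker\ad N\cap\operatorname{im}\ad N^-=0$, a contradiction. So $\eta=0$ and $[n,e]=0$.

The differential of $f_e$ along $Y$ also vanishes at $y$. By the first part of \eqref{eq:m}, this says that $e\xi^a+\xi^ae=0$ for all $a$. Now split the $\xi^a$ and the $n_v$ into $r$-homogeneous maps between strings, choosing bases of the spaces $\rho_{\tau,v}$. These maps commute or anticommute with $e$, and they have positive degree by Lemma \ref{l:orders}. By Lemma \ref{l:strings}, they go from earlier strings to later ones.
\end{proof}

The next lemma deals with a single string. For tempered $\tau_v$ it is a case of Vogan's conjecture on Arthur packets, proved for $\GL_n$ by Cunningham--Ray \cite{CR} and Lo \cite{Lo}. We give a direct proof that also covers non-tempered $\tau_v$. The reduction to two closure relations is also used in \cite{Lo}.

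\begin{lemma}\label{l:vogan}
Suppose that $e$ has a single string. Let $O\subset V_v$ be an orbit such that $(N_v,1\otimes e)\in\SSupp\IC(O)$. Then $N_v\in O$.
\end{lemma}
\begin{proof}
Write $N$ and $e$ for $N_v$ and $1\otimes e$.

\emph{Step 1: two closure relations.} The Fourier--Sato transform sends $\IC(O)$ to a shift of $\IC(\widehat O)$, for a bijection $O\mapsto\widehat O$ between the orbits in $V_v$ and in $V_v^*$. It preserves singular supports in $V_v\times V_v^*$, up to a sign \cite[Sections 5.5 and 10.3]{KS90}. So $N$ lies in the closure of $O$, and $e$ lies in the closure of $\widehat O$.

Let $O^\vee$ be the orbit of a general covector conormal to $O$. The map $O\mapsto O^\vee$ is also a bijection \cite{Pya75}, and $O^\vee$ lies in the closure of $\widehat O$ for the same reason. Summing dimensions over all orbits gives $O^\vee=\widehat O$. Hence there are commuting operators $N'\in O$ and $e'\in\widehat O$.

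\emph{Step 2: gradings.} Let $h$ be the real grading of $\rho_v$ for which a constituent of degree $t$ becomes unitary after twisting by $|\cdot|^{-t}$. Then $V_v$ has degree $1$ and $V_v^*$ has degree $-1$. A unitary generic representation is a product of unitary discrete series twisted by real powers $\nu^u$ with $|u|<1/2$ \cite{Tad86}. So in a basis adapted to both $N$ and $e$ we have
\[
h=a+b+u+\text{const}.
\]
Here $a,b\in\frac12\ZZ$ are the positions of a basis vector in its Jordan strings for $N$ and for $e$, measured from the middle in the direction of increasing $h$. The function $u$ is constant along both kinds of strings.

On the sum of the degrees in one class modulo $\ZZ$, the function $u$ is constant modulo $\frac12\ZZ$. It therefore takes at most two values, which differ by $\frac12$. We subtract a constant from $h$ on each such summand to arrange that $h=a+b+u$ with $|u|\le\frac14$. For the trace form, $a$, $b$ and $u$ are orthogonal, so
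\begin{equation}\label{eq:norm}
\|h\|^2=\|a\|^2+\|b\|^2+\|u\|^2 .
\end{equation}

\emph{Step 3: an inequality.} The positions in homogeneous Jordan bases for $N'$ and $e'$ define the monodromy filtrations $\{a'\ge t\}$ and $\{b'\le t\}$, which do not depend on these bases. Choose one homogeneous basis that splits both filtrations, and regard $a'$ and $b'$ as diagonal matrices in it. The pairing $(h,a')$ does not depend on the splitting. In a Jordan basis, $h-a'$ is constant on each string, so $(h,a')=\|a'\|^2$. Likewise $(h,b')=\|b'\|^2$.

The subspace $G_t=\{b'\le t\}$ is $N'$-stable, since $N'$ commutes with $e'$. On the graded space of the first filtration, $(N')^{2s}$ maps degree $-s$ injectively to degree $s$ for $s\ge0$. It follows that $\tr(a'|G_t)\ge0$. Summation by parts gives
\[
(a',b')=-\tfrac12\sum_{t\in\frac12\ZZ}\tr(a'|G_t)\le0 .
\]
The entries of $a'+b'$ lie in $\frac12\ZZ$, and $|u|$ is the distance from $h$ to $\frac12\ZZ$. Therefore
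\[
\|u\|^2\le\|h-a'-b'\|^2\le\|h\|^2-\|a'\|^2-\|b'\|^2 .
\]
With \eqref{eq:norm}, this gives $\|a'\|^2+\|b'\|^2\le\|a\|^2+\|b\|^2$.

\emph{Step 4: conclusion.} A computation on one Jordan block shows that $\|a\|^2=\frac12\sum_{j\ge1}j\rk N^j$, and similarly for the other three operators. By Step 1, $\rk N^j\le\rk(N')^j$ and $\rk e^j\le\rk(e')^j$. So all these are equalities. The inequality for $N$ holds on each isotypic component of $\rho_v$, so it is an equality on each of them. These ranks determine the orbit, and hence $N\in O$.
\end{proof}

\begin{proposition}\label{p:fibre}
Let $e$ be arbitrary, and put $C_e^0=C_e\cap\Omega^0$.
\begin{enumerate}[label=(\roman*)]
\item There is a $T$-equivariant decomposition $\cP^0=Q_0\oplus Q_1$, where $Q_0$ is a sum of shifts of the skyscraper sheaf at the origin and $H^*_{C_e^0}(\Omega^0,Q_1)=0$.
\item The map $H(\Omega^+)\to H(C_e)$ is surjective.
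\end{enumerate}
\end{proposition}
\begin{proof}
(i) The space $\Omega^0$ is the product of the slices attached to the pairs consisting of a place of $S$ and a string. By Lemma \ref{l:restriction}, $\cP^0$ is a sum of shifts of products $Q$ of intersection complexes restricted to these slices. If each of the corresponding orbits passes through the base point of its slice, then $Q$ is the skyscraper sheaf. Otherwise $df_e(0)\notin\SSupp Q$, by Lemmas \ref{l:critical} and \ref{l:vogan} applied to one string. In that case the stalk of $R\Gamma_{C_e^0}Q$ at the origin vanishes. This stalk equals $H^*_{C_e^0}(\Omega^0,Q)$, because $r(t)$ contracts $\Omega^0$ and multiplies $f_e$ by $t$.

(ii) Put $\cG=R\Gamma_{C_e}\cP$. Its cohomology sheaves are locally constant along the orbits of $r(\RR_{>0})$ and of $c(\RR_{>0})$. The function $f_e$ is $c$-invariant, so it vanishes on $\Omega^-$. By Lemma \ref{l:critical}, $\cG$ vanishes on $\Omega^-\setminus0$. We claim that
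\begin{equation}\label{eq:vanishing}
H^*(\Omega\setminus\Omega^{\ge0},\cG)=0 .
\end{equation}
The argument is the usual one for hyperbolic localization; compare \cite{Bra03}.

Choose a Hermitian norm for which the weight spaces are orthogonal, and let $\mathbb S$ be the unit sphere of $\Omega^-$. The quotient of $\Omega\setminus\Omega^{\ge0}$ by $c(\RR_{>0})$ is $\Omega^{\ge0}\times\mathbb S$. Both $\cG$ and the action of $r$ descend to it. For $t>1$, the operator $r(t)$ stretches both components, and bringing the second one back to $\mathbb S$ by means of $c$ does not shrink the first. So the norm of the first component is nondecreasing along each orbit, and it tends to $0$ as $t\to0$. Each orbit therefore lies in the $\epsilon$-neighbourhood of $0\times\mathbb S$ for a nonempty interval of values of $t$. Restriction to this neighbourhood is then an isomorphism on cohomology \cite[Corollary 3.7.3]{KS90}. Letting $\epsilon\to0$ identifies the group in \eqref{eq:vanishing} with $H^*(\mathbb S,\cG)=0$.

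On $\Omega^{\ge0}$, the function $f_e$ depends only on the component in $\Omega^0$. So \eqref{eq:vanishing} gives
\[
H(C_e)=H(\Omega^+\times C_e^0)=H^*_{C_e^0}(\Omega^0,\cP^0),\qquad\text{while}\qquad H(\Omega^+)=H^*_{\{0\}}(\Omega^0,\cP^0).
\]
The map in (ii) is bijective on the summand $Q_0$, and its target is zero on $Q_1$.
\end{proof}

\subsection{Generation and absence of torsion}
For every order $w$, the function $f$ vanishes on $\Omega_w\times E_w^*$, since it is a sum of traces of strictly triangular operators there. Inclusion followed by integration over $L/B_w$ gives a map
\[
\iota_w:H_T(\Omega_w\times E_w^*)\longrightarrow H_L(C).
\]
Let $\fp_e\subset H_T^*$ be the ideal of $\operatorname{Lie}T_e$. For the orbit $O$ of $e$, put $\fq_O=\fp_e\cap H_L^*$. The ideal $\fq_O$ determines the partition into strings up to $W$, and hence determines $O$. It is zero only for $O=\{0\}$.

\begin{proposition}\label{p:generation}
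Let $A\subset E^*$ be closed and $L$-stable. Then $H_L(C_A)$ has a filtration whose subquotients are the modules $H_L(C_O)$ for the orbits $O\subset A$. The only possible associated prime of $H_L(C_O)$ is $\fq_O$. The images of the maps $\iota_w$ span $H_L(C)$.
\end{proposition}
\begin{proof}
Fix $O$, with $e$ and $w$ as above, and put $B=B_w$ and $B_e=B\cap L_e$. We first show that
\begin{equation}\label{eq:Borbit}
E_w^*\subset\overline O,\qquad E_w^*\cap O=Be .
\end{equation}
The orbit $Te$ is open in $(E^*)^0$. The cokernel of $\ad e:\fl^+\to(E^*)^+$ is dual to the centralizer of $e$ in $E^-$, which is zero by Lemma \ref{l:strings} with $\theta=1$. So $Be$ is open and dense in $E_w^*$. This gives the inclusion.

The Lie algebra of $B$ is $\fl^{\ge0}$. By Lemma \ref{l:strings} with $\theta=0$, the unipotent radical of $L_e$ has positive $c$-weights. Hence $B_e$ is a Borel subgroup of $L_e$, and $L\times^BBe=L/B_e$ is proper over $O$. The dense open subset $L\times^BBe$ of $L\times^B(E_w^*\cap O)$ is therefore also closed. This proves \eqref{eq:Borbit}.

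Thus $\iota_w$ factors through $H_L(C_{\overline O})$. Its composite with restriction to $C_O$ is
\[
H_T(\Omega^+\times E_w^*)\to H_B(\Omega^+\times Be)=H_{T_e}(\Omega^+)\to H_{T_e}(C_e)\to H_{L_e}(C_e)=H_L(C_O),
\]
where the last arrow is integration over $L_e/B_e$. The first arrow is surjective by Corollary \ref{c:induced}, and the last one by (H1). By Corollary \ref{c:induced} and Proposition \ref{p:fibre}(ii), the image of the middle arrow surjects onto $H(C_e)$. The Leray--Hirsch theorem then shows that the middle arrow is surjective and that $H_{T_e}(C_e)$ is free over $H^*_{T_e}$. The module $H_L(C_O)$ embeds in this free module, which gives the claim about associated primes.

Now suppose that $O$ is open in $A$. We have shown that $H_L(C_A)\to H_L(C_O)$ is surjective in all degrees. The long exact sequence therefore gives
\[
0\to H_L(C_{A\setminus O})\to H_L(C_A)\to H_L(C_O)\to0 .
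\]
The remaining claims follow by induction on the number of orbits.
\end{proof}

\begin{proposition}\label{p:torsion}
The $H_L^*$-module $H_L(C)$ is torsion-free.
\end{proposition}
\begin{proof}
By Proposition \ref{p:generation}, we must show that $\fq_O$ is not an associated prime when $O\ne\{0\}$. The ring $H_T^*$ is finite and flat over $H_L^*$. So it suffices to show that $\fp=\fp_e$ is not associated to $H_T(C)$. Put $\partial O=\overline O\setminus O$. By the same proposition, $\fp$ is not associated to $H_T(C_{\partial O})$.

The fixed locus of $T_e$ in $\Omega\times E^*$ is $\Omega^0\times(E^*)^0$. Let $C^0$ and $C^0_\partial$ be its intersections with $C$ and with $C_{\partial O}$. A point of $(E^*)^0$ outside $Te$ has smaller rank than $e$, so $C^0\setminus C_\partial^0$ is the part of $C^0$ over $Te$. The closed subsets $\Omega^+\times C^0\subset C$ and $\Omega^+\times C_\partial^0\subset C_{\partial O}$ contain all the $T_e$-fixed points. By (H2),
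\[
H_T(C)_\fp=H^*_{T,C^0}(Q_0\oplus Q_1)_\fp,\qquad H_T(C_{\partial O})_\fp=H^*_{T,C_\partial^0}(Q_0\oplus Q_1)_\fp .
\]
On the right, cohomology with supports is taken on $\Omega^0\times(E^*)^0$, and $Q_0,Q_1$ are the pullbacks of the complexes in Proposition \ref{p:fibre}(i).

The set $C^0$ contains $0\times(E^*)^0$. Hence $H^*_{T,C^0}(Q_0)$ is a free $H_T^*$-module, and the nonzero prime $\fp$ is not associated to it. For $Q_1$, the contribution of the part over $Te$ is $H^*_{T_e,C_e^0}(\Omega^0,Q_1)$. This is zero by Proposition \ref{p:fibre}(i). Therefore $H^*_{T,C^0}(Q_1)_\fp=H^*_{T,C^0_\partial}(Q_1)_\fp$ is a direct summand of $H_T(C_{\partial O})_\fp$, and $\fp$ is not associated to it either.
\end{proof}

\subsection{Comparison with automorphic forms}

\begin{theorem}\label{t:main}
Under the equivalence of Theorem \ref{t:local}, the representation $M_\sigma$ corresponds to the functor
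\[
(P_v)_{v\in S}\longmapsto R^W\otimes_{H_L^*}H^*_{L,Z_\sigma}(\Omega,\cP).
\]
The isomorphism is $R^W$-linear, and so commutes with $\TT$. In particular, for every level $K$,
\[
M_\sigma^K\simeq R^W\otimes_{H_L^*}H^*_{L,Z_\sigma}(\Omega,\cP_K).
\]
\end{theorem}
\begin{proof}
We identify representations with the corresponding functors of $(P_v)$. Put $\JJ=\KK\otimes_{H_T^*}H_T(C)$, with its semilinear action of $W$. Let $J_w\subset\JJ$ be $\delta^{-1}$ times the $R$-span of the image of $H_T(\Omega_w\times E_w^*)$. The only $T$-fixed point of $\Omega\times E^*$ is the origin. So by (H2) and Corollary \ref{c:induced}, $J_w$ is a lattice in $\JJ$ isomorphic to $I_w$. By \eqref{eq:reduction}, (H1), and Propositions \ref{p:generation} and \ref{p:torsion},
\[
R^W\otimes_{H_L^*}H_L(Z_\sigma)\simeq\sum_w\Tr(J_w)\subset\JJ .
\]
In view of Proposition \ref{p:lattices}, it is enough to find a $W$-equivariant isomorphism $\Theta:\JJ\to\II$ with $\Theta(J_w)=I_w$ for all $w$.

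Write $\II(\CC)$ and $\JJ(\CC)$ for the values on the constant sheaves. Both are lines over $\KK$. By Remark \ref{r:functors}, $\omega$ is a $W$-equivariant isomorphism $\II(\CC)\to\KK$. Forgetting supports gives a $W$-equivariant isomorphism $\omega':\JJ(\CC)\to\KK$. For $i\ne j$, put
\[
a_{ij}=\dim\Omega_{ij}-\dim\fl_{ij},\qquad b_{ij}=\dim E_{ij}=\dim E^*_{ji}.
\]
Proposition \ref{p:whittaker} and Lemma \ref{l:orders} give
\[
\omega(I_w(\CC))=R\cdot\prod_{i<_wj}(z_i-z_j)^{b_{ij}-a_{ij}} .
\]
The class of $\Omega_w\times E_w^*$ is the product of the weights of its normal space. Taking the factor $\delta^{-1}$ into account, we get
\[
\omega'(J_w(\CC))=R\cdot\prod_{i<_wj}(z_i-z_j)^{b_{ij}+a_{ji}} .
\]
The second fractional ideal is the first one multiplied by
\[
\gamma=\prod_{i\ne j}(z_i-z_j)^{a_{ij}} .
\]
This element is $W$-invariant and does not depend on $w$.

Both $\JJ$ and $\II$ are isomorphic to $I_w\otimes_R\KK$, which is absolutely irreducible. So there is a unique isomorphism $\Theta$ with $\omega\circ\Theta=\gamma^{-1}\omega'$. For $u\in W$, the isomorphism $u\Theta u^{-1}$ has the same normalization, so $\Theta$ is $W$-equivariant. The lattice $\Theta(J_w)$ is isomorphic to $I_w$, and hence equals $\kappa_wI_w$ for some $\kappa_w\in\KK^\times$. The two lattices have the same image under $\omega$, so $\kappa_w\in R^\times$. The last statement follows from Remark \ref{r:functors}.
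\end{proof}

\section{Spaces of eigenforms}\label{s:eigenforms}

\subsection{Eigenforms for all Hecke operators}
We regard each $\IC_\pi$ as a pure complex of Hodge modules of weight $0$ \cite{Sai90}. By transversality, $\cP_K$ is pure of weight $0$ on $\Omega$. For a pure complex of weight $0$ and a closed subvariety $Z$, the group $H_Z^j$ has weights $\ge j$ and $H^j_c(Z)$ has weights $\le j$. Let $H_Z^{\mathrm{low}}$ be the sum over $j$ of the parts of weight $j$ in $H^j_Z$. Intersection complexes are self-dual up to shift and twist. So for our coefficients, $H_Z^{\mathrm{low}}$ is dual to $\Htop(Z)$.

\begin{lemma}\label{l:weights}\
\begin{enumerate}[label=(\roman*)]
\item Suppose that a connected reductive group $L'$ acts on the ambient variety, preserving $Z$ and the pure complex. Then $H^{\mathrm{low}}_Z=\CC\otimes_{H^*_{L'}}H^{\mathrm{low}}_{L',Z}$.
\item If the $P_v$ are pure of weight $0$, then $H^j_{L,Z_\sigma}(\Omega,\cP)$ is pure of weight $j$.
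\end{enumerate}
\end{lemma}
\begin{proof}
(i) By (H1), we may assume that $L'$ is a torus. If $L''$ is a subtorus of codimension one, there is a Gysin sequence
\[
H^{j-2}_{L',Z}(-1)\to H^j_{L',Z}\to H^j_{L'',Z}\to H^{j-1}_{L',Z}(-1).
\]
The last term has weights $>j$. Take the parts of weight $j$ and use induction on the rank.

(ii) A cocharacter of $T$ contracts $\Omega$, so the costalk of $\cP$ at the origin is pure. Hence $H^*_{T,\{0\}}(\Omega,\cP)$ is pure. By (H2), some nonzero homogeneous element of $H_T^*$ multiplies $H^*_{T,Z_\sigma}(\Omega,\cP)$ into the image of this group. The multiplication is injective by Proposition \ref{p:torsion}.
\end{proof}

\begin{theorem}\label{t:eigenforms}
The space of forms in $\cA^K$ on which $\TT$ acts by the character attached to $\sigma$ is isomorphic to $\Htop(Z_\sigma,\cP_K)$.
\end{theorem}
\begin{proof}
The involution $g\mapsto{}^tg^{-1}$ sends every irreducible representation to its contragredient. Applying it to $K$ therefore does not change $\cP_K$. So Theorem \ref{t:main} describes the linear dual of $\cA_\sigma^K$. By Lemma \ref{l:dense}, the dual of the eigenspace is
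\[
\CC\otimes_{H_L^*}H^*_{L,Z_\sigma}(\Omega,\cP_K).
\]
By Lemma \ref{l:weights}, this is $H^{\mathrm{low}}_{Z_\sigma}(\Omega,\cP_K)$.
\end{proof}

\begin{theorem}\label{t:chow}
If $S=\varnothing$, the eigenspace is dual to $\CH_*(Z_\sigma)\otimes\CC$.
\end{theorem}
\begin{proof}
We take Chow groups with complex coefficients. We have $\CH_*(Z_\sigma)=\CC\otimes_{H_L^*}\CH^L_*(Z_\sigma)$ by \cite[Section 6]{Bri97}. So it suffices to prove that the cycle map $\CH^L_*(Z_\sigma)\to H_L(Z_\sigma)$ is bijective.

Choose a total order on the classes $\tau\nu^\ZZ$ that occur in $\sigma$. By \eqref{eq:m}, each block of $Y$ joins two different classes. Write $Y=Y'\oplus Y''$ according to whether a block goes up or down in this order. Then $f$ is trilinear on $Y'\times Y''\times E^*$. Put
\[
Z'=\{(\xi',e)\in Y'\times E^*:f(\xi',\xi'',e)=0\text{ for all }\xi''\in Y''\}.
\]
Over each orbit $O\subset E^*$, this variety is an equivariant vector bundle. The group $L_e$ is an extension of a product of general linear groups by a unipotent group. So the equivariant cycle map of each such bundle is bijective, both sides being $H^*_{L_e}$. The localization sequences show that the equivariant cycle map of $Z'$ is bijective.

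The hypersurface $\{f=1\}\subset Y\times E^*$ is an affine space bundle over $Y\setminus Z_\sigma$, and also over $(Y'\times E^*)\setminus Z'$. By homotopy invariance, the three pairs
\[
(Y,\ Y\setminus Z_\sigma),\qquad(Y\times E^*,\ \{f=1\}),\qquad(Y'\times E^*,\ (Y'\times E^*)\setminus Z')
\]
have the same relative motivic cohomology, compatibly with Betti realization. The same holds for the finite-dimensional approximations to their Borel constructions. In bidegrees $(2j,j)$, the first and third pairs give the Chow groups of $Z_\sigma$ and of $Z'$. This transfers the result from $Z'$ to $Z_\sigma$.
\end{proof}

Following the terminology of shuffle algebras, we call a triple $(i,j,l)$ a \textbf{wheel} if $\tau_l=\tau_i\nu$ and $m(\tau_i,\tau_j)>0$.

\begin{corollary}\label{c:bound}
The eigenspace of level $K$ has dimension at least $\dim(\tau_1\times\dots\times\tau_k)^{KK^S}$. Equality holds if and only if $M_\sigma^K$ is free over $R^W$. This is the case when $k\le2$, and when no $\tau_j$ equals a $\tau_i\nu$. If $S=\varnothing$, it is the case if and only if $\sigma$ has no wheel.
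\end{corollary}
\begin{proof}
The two dimensions are the minimal number of generators and the rank of $M_\sigma^K$ over the local domain $R^W$. This gives the first two claims.

The scalars in $L$ act trivially, so $H_L(Z_\sigma)$ is obtained by base change from a torsion-free module over $H^*_{L/\GG_m}$. For $k\le2$ this is a polynomial ring in at most one variable, and the module is free. If $E=0$, freeness follows from the proof of Proposition \ref{p:generation}, since $0$ is the only orbit.

Let $S=\varnothing$. If there is no wheel, then $Z_\sigma=Y$ and the Chow group is one-dimensional. Suppose that $(i,j,l)$ is a wheel, and localize at $(z_i-z_j,z_j-z_l)$. By (H2), we may replace $Z_\sigma$ by the corresponding fixed locus. This is the quadric $\sum_a\xi^a_{jl}\xi^a_{ij}=0$, on which $T$ acts through a torus of rank two. Its Chow group has dimension $2$. So the localized module has rank one and needs two generators, and it is not free.
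\end{proof}

\begin{example}\label{ex:Z}
Let $F=\QQ$ and $S=\varnothing$. Then $m(\nu^s,\nu^{s'})$ is the multiplicity of $s'-s$ as a nontrivial zero of $\zeta$. For $n=3$, the wheels are the triples $(\nu^s,\nu^{s+\varrho},\nu^{s+1})$ with $\varrho$ such a zero. Then $Z_\sigma$ is the quadric above, and the eigenspace is a plane. All other eigenspaces are lines.

For general $n$, let $\varrho$ be a simple zero, and let $\sigma$ consist of the first $n$ terms of the sequence $\nu^0,\nu^\varrho,\nu^1,\nu^{1+\varrho},\nu^2,\dots$. Then
\[
Z_\sigma=\{\xi\in\CC^{n-1}:\xi_i\xi_{i+1}=0\text{ for all }i\}.
\]
The Chow group of a union of linear subspaces has the irreducible components as a basis. So the dimension $p_n$ of the eigenspace is the number of maximal subsets of $\{1,\dots,n-1\}$ without consecutive elements. It satisfies $p_1=p_2=1$, $p_3=2$ and $p_n=p_{n-2}+p_{n-3}$.
\end{example}

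\begin{example}\label{ex:wild}
Let $F=\FF_q(t)$ and $D=d[\infty]$ with $d\ge3$. Let $\eta$ be an idele class character of conductor $D$. Its $L$-function is a polynomial of degree $d-2$, so after an unramified twist we may assume that $L(1,\eta^{-1})=0$. Take $\sigma=(1,\eta,\nu)$, and let $K=K(D)$ be the principal congruence subgroup. Then $V_\infty=\Sigma_\infty$ is a line, and
\[
Z_\sigma=\Bigl\{\sum_a\xi^a_{23}\xi^a_{12}+n_\infty=0\Bigr\}.
\]
This is an affine space, so the constant sheaf contributes $1$ to $\dim\Htop$. The skyscraper sheaf at $n_\infty=0$ cuts out the quadric and contributes $2$. It corresponds to a representation induced from a character of $\GL_2\times\GL_1$, whose $K$-invariants have dimension $|\PP^2(\cO_D)|$. The eigenspace therefore has dimension
\[
|\operatorname{Fl}_3(\cO_D)|+|\PP^2(\cO_D)|,
\]
where $\operatorname{Fl}_n$ denotes the flag variety. The first term alone is the generic value.
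\end{example}

\subsection{Hecke graphs unramified at $x$}
Let $F=\FF_q(X)$, let $D=D'+d_x[x]$ be as in Theorem \ref{t:intro_graphs}, and put $S=\supp D$. Let $K(D)$ be the principal congruence subgroup, so that $\Bun_{G,D}(\FF_q)=G(F)\backslash G(\AA)/K(D)$. Fix a uniformizer $\pi_x$. For $1\le j\le n$, let $\Phi_j$ be the Hecke operator at $x$ of the double coset of $\operatorname{diag}(\pi_x1_j,1_{n-j})$. These are the adjacency operators of the graphs in \cite{KZ1}. We denote their joint eigenspace on all functions by $\mathcal E_\lambda$.

Recall that a $K(D)$-invariant function on $G(F)\backslash G(\AA)$ is an automorphic form as soon as it generates an admissible representation of $G(F_x)$ \cite[Section 5]{BJ79}. This applies to every eigenvector of the Bernstein centre at $x$.

\begin{theorem}\label{t:unramified_x}
Suppose that $d_x=0$. Then
\[
\mathcal E_\lambda\simeq\bigoplus_\sigma\Htop\bigl(L_x\times^LZ_\sigma,\cP_{K(D)}\bigr),
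\]
where $\sigma$ runs over the unordered tuples whose Satake parameter at $x$ has Hecke eigenvalues $\lambda$. For $D=0$, the summands are the duals of $\CH_*(L_x\times^LZ_\sigma)\otimes\CC$. The eigenspace for $\PGL_n$ is the sum of the terms with trivial central character.
\end{theorem}
\begin{proof}
The elements of $\mathcal E_\lambda$ are automorphic forms, so $\mathcal E_\lambda$ is the sum of its intersections with the spaces $\cA_\sigma$. The completion of the Hecke algebra of $x$ at $\lambda$ is the completion of $H^*_{L_x}$. It acts on $M_\sigma$ through the restriction $H_{L_x}^*\to H_L^*$. By Theorem \ref{t:main}, the dual of $\mathcal E_\lambda\cap\cA_\sigma$ is
\[
\CC\otimes_{H^*_{L_x}}H^*_{L,Z_\sigma}(\Omega,\cP_{K(D)})=\CC\otimes_{H^*_{L_x}}H^*_{L_x,\,L_x\times^LZ_\sigma}(L_x\times^L\Omega,\cP_{K(D)}).
\]
Now apply Lemma \ref{l:weights}. For $D=0$, use the equivariant cycle isomorphism from the proof of Theorem \ref{t:chow}.

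The element $\pi_x$ generates a subgroup of finite index in the ray class group of conductor $D$. Hence the centre of $G(\AA)$ acts semisimply on $\mathcal E_\lambda$, which gives the last claim.
\end{proof}

Only finitely many terms are nonzero, since at a given level there are finitely many cuspidal representations up to unramified twist. Let $h_D$ be the finite index that appeared at the end of the proof.

\begin{corollary}\label{c:borel}
Suppose that $d_x=0$. For $\PGL_n$, the terms of Theorem \ref{t:unramified_x} in which all $\tau_i$ are characters have total dimension at least
\[
h_D^{\,n-1}\,|\operatorname{Fl}_n(\cO_D)| .
\]
For $n=2$ equality always holds. For $D=0$ it holds if and only if none of these $\sigma$ has a wheel. In particular, if $D=0$, $n\ge3$ and $X$ has positive genus, the inequality is strict for some $\lambda$.
\end{corollary}
\begin{proof}
Let $W_x$ be the Weyl group of $L_x$. Since $k=n$, the extension $R^{W_x}\subset R^W$ is a finite extension of regular local rings of degree $|W_x|/|W|$. A finitely generated $R^W$-module is free over one of these rings if and only if it is free over the other.

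The module $M_\sigma^{K(D)}$ has rank $|\operatorname{Fl}_n(\cO_D)|$ over $R^W$ if all conductors divide $D$, and is zero otherwise. The sum of $|W_x|/|W|$ over the contributing $\sigma$ counts the ordered tuples of ray class characters with trivial product and prescribed values at $\pi_x$. This number is $h_D^{n-1}$. Comparing ranks with numbers of generators over $R^{W_x}$ gives the inequality, and Corollary \ref{c:bound} gives the cases of equality. In positive genus the zeta function of $X$ has a zero, which produces a wheel.
\end{proof}

For $n=2$, this number is the lower bound of \cite[Section 4.3]{KZ1}.

\subsection{Hecke graphs ramified at $x$}
Suppose that $d_x\ge1$ and that all $\lambda_j\ne0$. Consider the tuples $\chi=(\chi_1,\dots,\chi_n)$ of characters of $F_x^\times$ of conductor at most $d_x$ such that
\begin{equation}\label{eq:chi}
\lambda_j=q_x^{j(n-j)/2}\,(\chi_1\cdots\chi_j)(\pi_x),\qquad1\le j\le n .
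\end{equation}
If $\rho_x\simeq\chi_1\oplus\dots\oplus\chi_n$, fix such an isomorphism and put
\[
Z_{\sigma,\chi}=\bigl\{[g,y]\in L_x\times^LZ_\sigma:g(N_x+n_x)g^{-1}\text{ is upper triangular}\bigr\}.
\]
Let $\cP_{K(D')}$ be the complex given by $P_{K(D)_v}$ at the places $v\ne x$ and by the constant sheaf at $x$.

\begin{theorem}\label{t:ramified_x}
Under these assumptions,
\[
\mathcal E_\lambda\simeq\bigoplus_{(\sigma,\chi)}\Htop\bigl(Z_{\sigma,\chi},\cP_{K(D')}\bigr),
\]
where $\chi$ satisfies \eqref{eq:chi} and $\rho_x\simeq\bigoplus\chi_j$. The eigenspace for $\PGL_n$ is the sum of the terms with trivial central character.
\end{theorem}
\begin{proof}
Let $r_B$ be the normalized Jacquet functor of $G(F_x)$ for the upper triangular Borel subgroup. We apply Bernstein's stabilization theorem \cite{Bus01}. For any smooth representation, it identifies the part of the $K(D)_x$-invariants on which all $\Phi_j$ are invertible with the invariants of the diagonal part of $K(D)_x$ in the Jacquet module. The operator $\Phi_j$ becomes $q_x^{j(n-j)/2}\operatorname{diag}(\pi_x1_j,1_{n-j})$. So $\mathcal E_\lambda$ is the sum over $\chi$ of the $\chi$-eigenspaces in the Jacquet module of the smooth functions of level $D'$ away from $x$. The Bernstein centre acts on each of these by a character. Hence $\mathcal E_\lambda$ consists of automorphic forms.

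Passing to the contragredient exchanges the upper and lower Jacquet functors, and so does the involution $g\mapsto{}^tg^{-1}$. Therefore the $\chi$-eigenspace of $r_B\cA_\sigma$ is dual to the $\chi$-coinvariants of $r_BM_\sigma$. By second adjointness, the generalized $\chi$-component of $r_B$ is represented by the formal family
\[
\chi_n|\cdot|^{t_n}\times\dots\times\chi_1|\cdot|^{t_1}.
\]

Let $B_x\subset L_x$ and $V_\chi\subset V_x$ consist of the upper triangular elements. Let $P_\chi$ be the direct image of the constant sheaf under the proper map $L_x\times^{B_x}V_\chi\to V_x$. It is pure of weight $0$. By Theorem \ref{t:local}(ii), the family above corresponds to the completion of the functor
\[
P\mapsto H^*_{B_x,V_\chi}(V_x,P)=\Ext^*_{L_x}(P_\chi,P).
\]
By the Yoneda lemma, the generalized $\chi$-component of $r_BM_\sigma$ is the value of $M_\sigma$ on $P_\chi$. The variables $t_j$ act through $H^*_{B_x}$.

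Define $\Omega_\chi\subset L_x\times^L\Omega$ by the same condition as $Z_{\sigma,\chi}$. It is smooth by transversality. By Theorem \ref{t:main} and proper base change, the value in question at level $D'$ is the completion of
\[
H^*_{B_x,Z_{\sigma,\chi}}(\Omega_\chi,\cP_{K(D')}).
\]
This group is pure by Lemma \ref{l:weights}(ii). We divide by the $t_j$ and apply Lemma \ref{l:weights}(i) to the diagonal torus. The statement for $\PGL_n$ follows as in Theorem \ref{t:unramified_x}, using the comparison of the two graphs in \cite[Section 3.1]{KZ1}.
\end{proof}

For $\PGL_2$ and general $\lambda$, there are $h_D$ contributing pairs, and each $Z_{\sigma,\chi}$ is a point. The total is $h_D\,|\PP^1(\cO_{D'})|$, which is the generic dimension found in \cite[Section 4.4]{KZ1}.

\subsection{Relation to the residual spectrum}
Under Theorem \ref{t:main}, the functionals $\varepsilon_w$ that read off the constant terms correspond to the classes supported on the linear spaces $\Omega_w\times E_w^*$. Proposition \ref{p:generation} thus filters the space of automorphic forms according to which cuspidal exponents vanish.

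Suppose that $\sigma=(\tau,\tau\nu,\dots,\tau\nu^{k-1})$, and let $O\subset E^*$ be the open orbit. Proposition \ref{p:fibre} shows that $H(C_e)$ is one-dimensional for the intersection complexes of the orbits of the $N_v$, and zero for all the others. So the quotient $H_L(C_O)$ is a one-parameter deformation of the irreducible representation with local parameters $(\rho_v,N_v)$. These are the parameters of the residual representation attached to $\sigma$ by M{\oe}glin and Waldspurger \cite{MW89}. In this description, the residual representation is obtained by restricting to the open orbit.

\end{document}
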